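\documentclass{iopart}
\usepackage{iopams,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title{Complete finite size expansion of the dense loop model on a cylinder and its natural boundary in the complex loop weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free energy of the square lattice dense loop model on a cylinder of even circumference $L$ has an asymptotic expansion to all orders in $L^{-2}$ and $L^{-4\gamma/(\pi-\gamma)}$, where $2\cos\gamma$ is the loop weight. This covers the critical random cluster model for all $0<Q<4$. The first amplitudes beyond the conformal anomaly are found in closed form, which proves predictions of Nienhuis and Lukyanov. Apart from a countable set of points, the expansion continues to the whole disc $|\gamma-\pi/2|<\pi/2$, where the central charge is complex. The disc is maximal: singularities of the finite size free energies accumulate at every point of its boundary. The proof combines a differential equation for the outermost Bethe roots with analytic continuation of the expansion from the free fermion point.
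\end{abstract}
\maketitle

\section{Introduction}

Consider the square lattice on an infinite cylinder of even circumference $L=2N$. In the dense loop model the four bonds at each site are paired in one of the two non-crossing ways. A contractible loop has weight $w$ and a non-contractible loop has weight $v$. For $w=v=\sqrt Q$ the loops are the cluster boundaries of the self-dual random cluster model \cite{BKW}. We write $f_L$ for the logarithm of the partition function per site. The densities of the two kinds of loops are $\nu_c=w\partial_wf_L$ and $\nu_{nc}=v\partial_vf_L$.

Povolotsky \cite{P} computed both densities exactly at the percolation point $w=v=1$, where Baxter's T-Q equation has an explicit solution. Their $L^{-2}$ terms agree with conformal field theory (CFT) \cite{BCN,KZ}. He asked whether the higher terms have any universal content.

The expected answer is that the higher terms come from irrelevant operators, for any $Q<4$. Descendants of the identity give integer powers of $L^{-2}$. The second thermal operator, whose dimension was found by Nienhuis \cite{N}, gives a $Q$-dependent power. Such terms were seen in Bethe ansatz calculations \cite{WE,ABB}, and Lukyanov \cite{Luk} derived their amplitudes for the XXZ chain from an effective Hamiltonian. A recent treatment of finite size series through deformations of the continuum theory is \cite{APT}. These derivations are not rigorous. Rigorous work on the Bethe equations gives the bulk free energy \cite{K,DKKMT}, and expansions to all orders at non-zero magnetization \cite{K}. In the latter case the Bethe roots stay bounded and the $Q$-dependent powers do not appear. The loop model has zero magnetization, and its roots spread to infinity.

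The same operator matters when $Q$ is complex. The Potts CFT is believed to continue to a complex CFT \cite{GRZ}. Jacobsen and Wiese \cite{JW} singled out a critical domain of the $Q$-plane, bounded by the curve on which the second thermal operator stops being irrelevant. They tested the continuation numerically on a triangular lattice model. The Bethe equations with complex anisotropy were studied in \cite{Y}.

Here we prove the complete expansion for $0<Q<4$, compute its first coefficients, and continue it over the critical domain. We also prove that the boundary of this domain is a natural boundary for the lattice model. At complex weights our statements concern the analytic continuation of the leading transfer matrix eigenvalue. We do not prove that this eigenvalue remains the largest in modulus.

The proof has three steps. We first construct the Bethe roots for complex weights with only $o(1)$ accuracy. For the outermost roots we use the spectral problem of Dorey and Tateo and of Bazhanov, Lukyanov and Zamolodchikov \cite{DT,BLZ}; see \cite{CM} for rigorous work on the associated infinite Bethe system. Next we obtain the complete expansion near the free fermion point, where the nonlinear integral equation of \cite{KBP,DdV} is a contraction. Finally we show that such an expansion spreads to any domain on which the free energies are holomorphic and bounded.

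\section{Results}

We set $w=2\cos\gamma$, $v=2\cos\varphi$ and
\[
\tau=\frac\pi\gamma,\quad \alpha=\frac{\gamma}{\pi-\gamma},\quad a=\frac1{2\alpha}=\frac{\tau-1}2,\quad b=1-\frac1\tau,\quad \mu=\frac{\varphi}{\pi-\gamma}.
\]
The effective central charge is $c=1-6\varphi^2/(\pi(\pi-\gamma))$, and $c_0$ is its value at $\varphi=\gamma$. The weights $0<w<2$, $0<v\le2$ correspond to the rectangle $\cR=\{0<\gamma<\pi/2,\ -\pi/2<\varphi<\pi/2\}$. We also need the disc
\[
\mathbb D=\{|\gamma-\pi/2|<\pi/2\}=\{\re\alpha>0\}=\{\re\tau>1\}.
\]

Asymptotic series have the following meaning. We say that $h_L\sim\sum_i h_iL^{-\sigma_i}$ on an open set of parameters if, for every point of the set and every $A$, the sum of the terms with $\re\sigma_i\le A$ at that point is holomorphic in a neighbourhood of it and differs there from $h_L$ by $O(L^{-A})$ uniformly. Individual coefficients may have poles where two exponents coincide. The poles then cancel and may leave powers of $\log L$. By Cauchy's formula, such a series can be differentiated in the parameters.

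\subsection{Free energy}

\begin{theorem}\label{t1}
There is a connected, open and dense set $\Omega\subset\mathbb D\times\mathbb C$ containing $\cR$ with the following property. Every compact subset of $\Omega$ lies in a domain to which $f_L$ continues holomorphically from $\cR$ for all large $L$, and on $\Omega$
\begin{equation}\label{main}
\fl f_L\sim f_\infty+\sum_{k\ge1}\sum_{m\ge0}f_{km}L^{-2k-4m\alpha},\qquad
f_\infty=\int_0^\infty\frac{\sinh((\pi-\gamma)x)\tanh\gamma x}{x\sinh\pi x}\,dx.
\end{equation}
The coefficients are holomorphic except for poles at rational $\alpha$. The first three are
\begin{eqnarray}
f_{10}=\frac{\pi c}6,\qquad
f_{20}=\frac{\pi^2}{144}\left[c^2\tan\frac{\pi\tau}2-B\left(c^2+4c+\frac{2c_0}5\right)\right],\label{f20}\\
f_{11}=H\,\frac{\Gamma(1+\alpha+\mu)\Gamma(1+\alpha-\mu)}{\Gamma(\mu-\alpha)\Gamma(-\mu-\alpha)},\label{f11}
\end{eqnarray}
where
\[
\fl B=\frac{b\,\Gamma(3a+\frac32)\Gamma(a)^3}{3\,\Gamma(3a)\Gamma(a+\frac12)^3},\qquad
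H=\frac\pi2\tan(\pi\alpha)\,\frac{\Gamma(1+\alpha)^2}{\Gamma(\frac32+\alpha)^2}
\left(\frac{\sqrt\pi\,\Gamma(1+a)}{2\,\Gamma(\frac32+a)}\right)^{4\alpha}.
\]
On the line $\varphi=\gamma$, and on each line $\varphi=\mathrm{const}\in(-\pi/2,\pi/2)$, the set $\Omega$ omits at most countably many $\gamma\in\mathbb D$.
\end{theorem}

\subsection{Natural boundary}

\begin{theorem}\label{t2}
Restrict $f_L$ to one of these lines. Let $\mathcal U$ be a small disc centred at a point $\gamma\ne\pi$ of $\partial\mathbb D$, and let $\mathcal V$ be a disc whose closure lies in $\mathcal U\cap\Omega$. Then for infinitely many $L$ the function $f_L$ has no holomorphic continuation from $\mathcal V$ to $\mathcal U$.
\end{theorem}

Thus branch points or zeros of the continued eigenvalue accumulate at every point of the circle $\partial\mathbb D$. The bulk free energy does not show this, since $f_\infty$ is holomorphic across the circle at every $\gamma\neq0$.

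\subsection{Densities of loops}

At $\varphi=\gamma$ we have $\nu_c=-\cot\gamma\,\partial_\gamma f_L$ and $\nu_{nc}=-\cot\gamma\,\partial_\varphi f_L$. Hence (\ref{main}) gives both densities to all orders for every $0<Q<4$. For $1<Q<4$, that is $0<\alpha<1/2$, we get
\begin{equation}\label{nunc}
\nu_{nc}=\frac{2\alpha\cot\gamma}{L^2}-\frac{H\cot\gamma\;\Gamma(1+2\alpha)}{(\pi-\gamma)\Gamma(-2\alpha)}\,L^{-2-4\alpha}+o(L^{-2-4\alpha}).
\end{equation}
The second term is strictly positive. So the correction-to-scaling exponent is exactly $4\alpha$, which is $4/3$ for $Q=2$ and $4/5$ for $Q=3$. This term cancels in $\nu_c+\nu_{nc}$, because $f_{11}$ vanishes on the line $\varphi=\gamma$.

\subsection{Comparison to earlier results}

The terms $f_\infty$ and $f_{10}$ are the familiar ones \cite{Bax,BCN,ABB}. The exponent $4\alpha$ is the one predicted in \cite{N}. For the energy of the twisted XXZ chain our proof gives (\ref{f20}) and (\ref{f11}) with $B$ replaced by $-B$. These are formulas (4.3) and (4.4) of \cite{Luk} at zero total spin. The map $Q=4\cos^2\gamma$ takes $\partial\mathbb D$ to the boundary of the critical domain, equation (47) of \cite{JW}.

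At the percolation point $\alpha=1/2$, both $f_{20}$ and $f_{11}$ contribute at order $L^{-4}$. As $\gamma=\varphi\to\pi/3$ we have $B\to35/(6\pi)$ and $c\tan(\pi\tau/2)\to-5/(3\pi)$. Therefore
\[
\partial_\varphi f_{20}\to\frac{10}9,\qquad \partial_\varphi f_{11}\to-\frac16,\qquad (\partial_\gamma+\partial_\varphi)f_{20}\to\frac{205}{144}.
\]
The $L^{-4}$ coefficients of $\nu_{nc}$ and $\nu_c$ are then $-17/(18\sqrt3)$ and $-23/(48\sqrt3)$. Both agree with the exact formulas of \cite{P}.

\section{From loops to Bethe equations}

On $\cR$, $e^{Lf_L}$ is the Perron root of the loop transfer matrix, which acts on planar pairings of $L$ points on the boundary of a punctured disc. This root is simple and analytic in $(\gamma,\varphi)$. The matrix has the same characteristic polynomial as the six-vertex transfer matrix with weights $1,1,2\cos(\gamma/2)$, twist $\varphi$ and $N$ up arrows \cite{BKW,MS}. Put $\mathcal Q(\theta)=\prod_{k=1}^N\sinh((\theta-\theta_k)/\tau)$ and
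\begin{eqnarray}
\fa_L(\theta)=e^{2i\varphi}\left(\frac{\sinh((\theta-i\pi/2)/\tau)}{\sinh((\theta+i\pi/2)/\tau)}\right)^L\frac{\mathcal Q(\theta+i\pi)}{\mathcal Q(\theta-i\pi)},\nonumber\\
\Lambda_L(\theta)=e^{-i\varphi}\left(\frac{\sinh((\theta+i\pi/2)/\tau)}{\sin(\gamma/2)}\right)^L\frac{\mathcal Q(\theta-i\pi)}{\mathcal Q(\theta)}\,(1+\fa_L(\theta)).\label{eig}
\end{eqnarray}
If distinct roots solve the Bethe equations $\fa_L(\theta_j)=-1$ and the Bethe vector is non-zero, then $\Lambda_L(0)$ is an eigenvalue \cite{Bax,ABB}. Let
\[
t(u)=\log\tan(\pi u/L),\qquad \ell=\log 2L .
\]
At the free fermion point $(\gamma,\varphi)=(\pi/2,0)$ the roots $\theta_k=t(k-\frac12)$ give a Slater determinant with consecutive momenta. Its components have one sign, so it is the six-vertex Perron vector.

Define odd functions $P$ and $\Theta$ by
\[
\fl P'(\theta)=\frac{2\sin\gamma}{\tau(\cosh(2\theta/\tau)-\cos\gamma)},\qquad
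\Theta'(\theta)=2\pi K(\theta)=\frac{2\sin2\gamma}{\tau(\cosh(2\theta/\tau)-\cos2\gamma)}.
\]
Let $G$ be the resolvent kernel, so that $1-G*$ inverts $1+K*$. The Fourier transforms are
\begin{eqnarray}
\fl \widehat{P'}(k)=\frac{2\pi\sinh\pi ak}{\sinh(\pi\tau k/2)},\qquad
\hat K(k)=\frac{\sinh(\pi(\tau-2)k/2)}{\sinh(\pi\tau k/2)},\nonumber\\
\fl \hat G(k)=\frac{\sinh(\pi(\tau-2)k/2)}{2\sinh(\pi ak)\cosh(\pi k/2)}.\label{G}
\end{eqnarray}
For every $\gamma\in\mathbb D$ these kernels are holomorphic and decay exponentially in a strip around the real axis. We note that
\[
P'-G*P'=1/\cosh,\qquad \pi\mu(1+\hat K(0))=2\varphi .
\]
Now $\fa_L=e^{iz_L}$ with $z_L=\pi N+LP+2\varphi-\sum_k\Theta(\cdot-\theta_k)$. By the first identity,
\begin{equation}\label{zL}
\fl z_L(\theta)=2L\arctan e^\theta+2\varphi-\sum_{k=1}^N\int_{k-1}^k\left[\Theta(\theta-\theta_k)-\Theta(\theta-t(u))\right]du .
\end{equation}
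Near the left end of the row of roots we use $s=\theta+\ell$. The limit of (\ref{zL}) is then
\begin{equation}\label{z}
z(s)=e^s+2\varphi-\sum_{k\ge1}\int_{k-1}^k\left[\Theta(s-s_k)-\Theta(s-\log2\pi u)\right]du .
\end{equation}
The symmetry $(\theta,\varphi,\fa_L)\to(-\theta,-\varphi,1/\fa_L)$ exchanges the two ends.

All estimates below are locally uniform in the parameters, and $\epsilon$ denotes a small positive constant.

\begin{lemma}\label{edge}
Suppose that $\theta_k=t(k+O(1))$ for $k_0<k\le N-k_0$, with $k_0$ large and fixed, and that the first and last $k_0$ roots are $-\ell+O(1)$ and $\ell+O(1)$ respectively. Suppose that $\theta_k+\ell\to s_k$ for each $k$. Then $e^{iz}$ is meromorphic in $\mathbb C$, and $\fa_L(s-\ell)\to e^{iz(s)}$ locally uniformly away from the points $s_k\pm i\pi+i\pi\tau\mathbb Z$.
\end{lemma}

\begin{proof}
Let $s$ range over a disc and take $M$ large. For $k>M$ the function $\Theta$ in (\ref{zL}) is given by its convergent series at $-\infty$. The $k$th term is $O(k^{-1-\epsilon})$ for $k\le N/2$, and the remaining terms add up to $O(L^{-\epsilon})$. The first $M$ roots contribute meromorphic factors $e^{-i\Theta}$.

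This leaves $\int_0^M\Theta(\theta-t(u))du$. It is the integral of $\Theta(s-x)L/(2\pi\cosh(x-\ell))$ over $x<t(M)+\ell$. Deform the path to the half-line $s+(-\infty,R]$, with $R$ large, followed by a segment to the end point. On the half-line $\Theta$ has real argument, and on the segment its series converges. So the integral is holomorphic in the disc and converges as $L\to\infty$.
\end{proof}

\section{T-Q equation at the edge and its solution}

Following \cite{DT,BLZ}, we look for the numbers $s_k$ in the spectrum of
\begin{equation}\label{ode}
\psi''(y)=\left(e^{2y}+e^{2\lambda/\tau+2by}+p^2\right)\psi(y),\qquad p=-\varphi/\pi .
\end{equation}
We need this spectrum for all $\gamma\in\mathbb D$. There $0<\re b<1$.

\subsection{The Liouville variable}

Put
\[
\fl \xi=e^{2y/\tau},\qquad W(y)=\frac\tau2\int_0^\xi x^{a-1}(1+x)^{1/2}dx,\qquad C=\frac{\sqrt\pi\,\Gamma(a)}{\Gamma(a+\frac12)},
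\]
so that $W'^2=e^{2y}+e^{2by}$. Continued from $\xi>0$ to $|\xi|>1$, this function is
\begin{equation}\label{Winf}
W=\frac{C}{2\cos\pi a}+e^y(1+\mbox{power series in }1/\xi).
\end{equation}
When $\cos\pi a=0$ one takes the limit in $a$.

\begin{lemma}\label{sector}
Let $\re a>0$. The inverse function with $by=\log(bW)+o(1)$ at $W=0$ extends holomorphically to the sector $\Sigma=\{|\arg(W/C)|<\pi\re a\}$ of the Riemann surface of the logarithm. In $\Sigma$ we have $\xi\ne-1$. As $W\to\infty$ in a closed subsector, (\ref{Winf}) holds and $y=\log W+o(1)$.
\end{lemma}

\begin{proof}
The points $W_\pm=\frac12Ce^{\pm i\pi a}$ lie on the two sides of $\Sigma$. Attach a quadrant with corner $W_\pm$ along the unbounded part of each side. We get a polygon with vertices $0,W_+,\infty,W_-$ and angles $3\pi/2$ at $W_\pm$. For real $a$ it is the Schwarz--Christoffel image of the $\xi$-plane cut along the negative axis, and the lemma follows.

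For non-real $a$, glue $rW_-$ to $rW_+$ for $0<r\le1$, and $(1-ir)W_-$ to $(1+ir)W_+$ for $r\ge0$. Both gluing maps are complex affine. The second has multiplier $e^{i\pi\tau}$ and fixed point $W_*=C/(2\cos\pi a)$. The result is a Riemann sphere with three marked points, at which local coordinates are $W^{1/a}$, $(W-W_\pm)^{2/3}$ and $(W-W_*)^{-2/\tau}$. Choose a global coordinate $\xi$ that places these points at $0,-1,\infty$.

Since the gluing is affine, $d\log(dW/d\xi)$ is a single-valued meromorphic form. It has simple poles at the marked points only, with residues $a-1$ at $0$ and $1/2$ at $-1$. Hence $dW/d\xi$ is a constant times $\xi^{a-1}(1+\xi)^{1/2}$. On the connected set $\{\re a>0,\ \cos\pi a\ne0\}$ the surfaces vary by quasiconformal maps that depend continuously on $a$. So $\xi$ depends continuously on $a$ \cite{AB}. The constant and all branches are therefore the continuations of those for real $a$.
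\end{proof}

Shift $y$ by $\lambda$ and put $\kappa=e^\lambda$. Then $\Psi=W'^{1/2}\psi$ satisfies $d^2\Psi/dW^2=(\kappa^2+U)\Psi$, where
\begin{equation}\label{U}
U=\frac{p^2\tau^2-a^2+(1-a)r-\frac54r^2}{\tau^2\xi^{2a}(1+\xi)},\qquad r=\frac\xi{1+\xi}.
\end{equation}
Write $U=U_0+V$ with $U_0=(\mu^2-\frac14)W^{-2}$. In closed subsectors of $\Sigma$ we have $V=O(W^{-2})$, and near zero
\begin{equation}\label{V}
V=V_1W^{2\alpha-2}+O(W^{4\alpha-2}),\qquad V_1=\frac{2\alpha\, b^{2\alpha}(\alpha^2-\mu^2)}{1+2\alpha}.
\end{equation}
These bounds are locally uniform in $a$, by the series at $\xi=0,\infty$ and compactness in between.

\subsection{The spectrum}

Let $\Omega_1\subset\mathbb D\times\mathbb C$ be the set where $\pm p\ne m+nb$ for all integers $m,n\ge0$ not both zero. It is the complement of an analytic hypersurface, so it is connected. On $\Omega_1$ equation (\ref{ode}) has a Frobenius solution $\chi_p$. It equals $e^{py}$ times an entire function of $e^{2y}$ and $e^{2\lambda/\tau+2by}$ with constant term $1$. Liouville--Green theory \cite{O} gives a unique solution with
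\[
\psi(y,\lambda)\simeq e^{-y/2}\exp\left(-e^\lambda W(y-\lambda)\right),\qquad \re y\to+\infty,\quad|\im y|<3\pi/2 .
\]
It is holomorphic in all parameters. With $\Wr$ denoting the Wronskian, we define
\[
q(s)=q_p(s)=\Wr[\psi,\chi_p],\qquad \lambda=s+i\pi\tau/2-\log C .
\]
Formula (\ref{Winf}) gives
\begin{equation}\label{per}
q(s)=\exp(-ie^s)\,q(s-i\pi\tau).
\end{equation}
We therefore count the zeros of $q$ modulo $i\pi\tau$, that is, in the variable $E=-e^{2\lambda/\tau}=(e^s/C)^{2/\tau}$. At $E=0$ the equation is Bessel's and $q$ is a non-zero multiple of $\Gamma(1+p)$. So the zeros stay away from $E=0$.

The functions $\psi_k=\psi(y+ik\pi,\lambda+ik\pi)$ also solve (\ref{ode}), and $\Wr[\psi_k,\psi_{k+1}]$ is a non-zero constant independent of $k$. Hence $\psi_1+\psi_{-1}=T\psi_0$, with $T$ entire in $s$ and $p$. The same shift with $k=1$ multiplies $\chi_p$ by $e^{i\pi p}$. Taking Wronskians with $\chi_p$, we get the T-Q equation
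\begin{equation}\label{TQ}
T(s)q(s)=e^{i\varphi}q(s+i\pi)+e^{-i\varphi}q(s-i\pi).
\end{equation}

\begin{proposition}\label{spec}
On $\Omega_1$ the zeros of $q$ can be listed with multiplicity as $s_1,s_2,\dots$ so that $\im s_k\to0$ and
\begin{equation}\label{sk}
e^{s_k}=\pi(2k-1-\mu)+o(1).
\end{equation}
The function (\ref{z}) built from them satisfies
\begin{equation}\label{zq}
e^{iz(s)}=e^{2i\varphi}q(s+i\pi)/q(s-i\pi).
\end{equation}
\end{proposition}

\begin{proof}
Let $\re s\to+\infty$ with $-\pi\re\tau+\epsilon\le\im s\le-\epsilon$. By Lemma \ref{sector} there is a ray in $\Sigma$ on which $x=\kappa W$ has $|\arg x|\le\pi/2-\epsilon/2$. On this ray $\int_{|x|\ge1}|\kappa^{-2}V(x/\kappa)||dx|\to0$. So the Volterra equation from infinity gives $\psi\to(2/\pi b)^{1/2}K_\mu(x)$, with derivatives, near $|x|=1$. There $\xi\to0$, so the Frobenius series tends to that of $I_{-\mu}(x)$. Taking the Wronskian, we obtain
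\begin{equation}\label{D}
q(s)=(2b/\pi)^{1/2}\,\Gamma(1-\mu)(2b)^{-\mu}e^{\mu\lambda/\tau}D(s),\qquad D(s)\to1.
\end{equation}

Now let $s$ lie in a thin strip around the positive axis. Since $\re\tau>1$, formula (\ref{D}) applies at $s-i\pi$ and at $s+i\pi-i\pi\tau$. With (\ref{per}) it gives
\begin{equation}\label{ratio}
e^{2i\varphi}\frac{q(s+i\pi)}{q(s-i\pi)}=\exp(ie^s+i\pi\mu)\,\frac{D(s+i\pi-i\pi\tau)}{D(s-i\pi)}.
\end{equation}
Expanding $\psi_{\pm1}$ in $\chi_{\pm p}$ shows that $T$ is a non-zero constant times
\[
p^{-1}\left[e^{2i\varphi}q_p(s+i\pi)q_{-p}(s-i\pi)-e^{-2i\varphi}q_p(s-i\pi)q_{-p}(s+i\pi)\right].
\]
By (\ref{D}) and (\ref{ratio}), $T\exp(-ie^s)$ tends to a non-zero limit independent of $p$. The maximum principle in $p$ covers $p=0$. Thus the distant zeros of $q$ are exactly the points of the thin strip at which (\ref{ratio}) equals $-1$. By Rouch\'e's theorem they are simple and obey (\ref{sk}), up to a shift of the index. By Hurwitz's theorem this shift is constant on $\Omega_1$. It vanishes at $\tau=2$, where (\ref{ode}) is the Morse equation, $C=\pi$ and $E_k=2k-1+2p$.

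Both sides of (\ref{zq}) are meromorphic in $s$ and the parameters. So it suffices to prove it for $1<\tau<2$ and real $p$. Then $\exp(W_*e^\lambda)q$ is an entire function of $E$ of order $\tau/2<1$. By Hadamard's theorem the right side of (\ref{zq}) is
\[
e^{2i\varphi}\prod_k\frac{1-e^{2i\gamma}E/E_k}{1-e^{-2i\gamma}E/E_k}.
\]
Replace $\Theta$ in (\ref{z}) by $\vartheta=\Theta-\Theta(-\infty)$. The sum and the integral now converge separately, and $\int_0^\infty\vartheta(s-\log2\pi u)du=\hat K(i)e^s=-e^s$. Hence $z=2\varphi-\sum_k\vartheta(s-s_k)$, which gives the same product.
\end{proof}

\subsection{The set $\Omega$}

Let $\Omega_2\subset\Omega_1$ be the set where, for both signs of $\varphi$, the zeros are simple and no two of them differ by $i\pi$ modulo $i\pi\tau$. By (\ref{sk}), only finitely many zeros are involved locally. So $\Omega_1\setminus\Omega_2$ is an analytic subset of $\Omega_1$. On $\Omega_2$, equations (\ref{TQ}) and (\ref{zq}) give the edge Bethe equations $e^{iz(s_j)}=-1$. Their linearization is the Gaudin matrix
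\[
J_{jk}=\frac{z'(s_j)\delta_{jk}+2\pi K(s_j-s_k)}{\pi(2k-1)},
\]
which acts on bounded sequences. We define $\Omega$ as the part of $\Omega_2$ where $J$ is injective for both signs of $\varphi$.

\begin{proposition}\label{omega}
The set $\Omega$ is open, connected and dense, and it contains $\cR$ and $(\pi/2,0)$. Its complement on each line in Theorem \ref{t1} is countable.
\end{proposition}

\begin{proof}
Call a matrix small if its $j$th row has $\ell^1$ norm $O(j^{-\epsilon})$. Small matrices are compact on $\ell^\infty$. For a kernel $F$ write $[F]_{jk}=F(\log j-\log k)/k$. By (\ref{z}) and (\ref{sk}), $z'(s_j)=2\pi j+O(1)$ and $J-1-[K]$ is small. Comparing sums with integrals shows that $[G][K]$ and $[K][G]$ differ from $[G*K]$ by small matrices. So $1-[G]$ is a two-sided inverse of $J$ modulo small matrices.

Thus $J$ is locally a holomorphic family of Fredholm operators. At $(\pi/2,0)$ it is the identity. Its index is therefore zero, and $\Omega_2\setminus\Omega$ is analytic. We have obtained $\Omega$ by removing a proper analytic subset three times. Each removal preserves openness, connectedness and density. On a line that meets $\Omega$ each removes a discrete set. It remains to prove $\cR\subset\Omega$.

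On $\cR$ we have $|p|<1/2<b$, so $\cR\subset\Omega_1$. The Wronskian of the solutions $\chi_p$ at two values of $E$ is $O(e^{2(p+b)y})$ and vanishes at $-\infty$. Lagrange's identity then shows that the zeros $E_k$ are real and simple. They cannot cross $E=0$, so they are positive, as at $\tau=2$. We can take all $s_k$ real, and $\cR\subset\Omega_2$.

We claim that $T\ne0$ for $E>0$. Otherwise $\psi_1$ is proportional to $\psi_{-1}$, and hence to its own complex conjugate. Normalize it to be real for real $y$. On a line $y=r-i\beta$ with $\pi/2<\beta\le\pi$ it decays as $r\to+\infty$, so
\[
I(\beta):=\lim_{r\to-\infty}\im(\bar\psi_1\psi_1')=-\int\im(e^{2y}-Ee^{2by})\,|\psi_1|^2dr .
\]
This is negative at $\beta=\pi/(2b)$ and positive at $\beta=\pi$. On the other hand, $\psi_1=c_-\chi_{-p}+c_+\chi_p$ with real $c_\pm$, which gives $I(\beta)=-2pc_-c_+\sin2p\beta$. For $p=0$ one gets a multiple of $\beta$ instead. Neither function changes sign on $(0,\pi]$. This proves the claim.

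Differentiating (\ref{TQ}) at $s_j$ now gives $z'(s_j)\neq0$. By continuity from $(\pi/2,0)$, $z'(s_j)>0$ on $\cR$. Suppose $Ju=0$ with $u$ real and bounded. Applying $1-[G]$ gives $u_j=O(j^{-\epsilon})$. With $x_j=u_j/(2j-1)$ we therefore have the absolutely convergent identity
\[
\sum_jz'(s_j)x_j^2+2\pi\sum_{j,k}K(s_j-s_k)x_jx_k=0 .
\]
Since $\hat K\ge0$ for $\tau\ge2$, it forces $u=0$.
\end{proof}

\section{Joining the two edges}

\begin{proposition}\label{glue}
Take a relatively compact subdomain of $\Omega$ containing $(\pi/2,0)$. For large $L$ the Bethe equations have a solution on it for which $\Lambda_L(0)$ is a holomorphic, nowhere vanishing eigenvalue that continues the Perron root. For this solution $\fa_L(s-\ell)\to e^{iz(s)}$.
\end{proposition}

\begin{proof}
We first work near one point of $\Omega$. Let $s_k^\pm$ be the zeros for the twists $\pm\varphi$, and fix a large $k_0$. Set
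\[
\theta_k^0=s_k^+-\ell\quad(k\le k_0),\qquad \theta_k^0=t(e^{s_k^+}/2\pi)\quad(k_0<k\le N/2).
\]
Define the remaining $-\theta^0_{N+1-k}$ from $s_k^-$ in the same way. Put
\[
\fl \theta_k=\theta_k^0+\frac{u_k}{d_k},\qquad d_k=\frac{2\pi}{t'(k-\frac12)}=L\sin\frac{\pi(2k-1)}L,\qquad F_j(u)=-i\log(-\fa_L(\theta_j)).
\]
We solve $F(u)=0$ in the maximum norm. Call a sequence $j=j(L)$ a bulk sequence if $\min(j,N-j)\to\infty$. Any sequence has a subsequence that is either a bulk sequence or at a fixed distance from one end.

\emph{The residual.} At a fixed distance from an end, $F_j(0)\to0$ by Lemma \ref{edge} and the edge Bethe equations. In the bulk, $\theta_k^0=t(k-\frac12-\frac\mu2+o(1))$ by (\ref{sk}). Near $\theta_j^0$ the sum in (\ref{zL}) is then a Riemann sum with limit $\pi\mu\hat K(0)$. Hence
\begin{equation}\label{bulk}
z_L(\theta)=2L\arctan e^\theta+\pi\mu+o(1).
\end{equation}
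At $\theta_j^0$ this equals $\pi(2j-1)+o(1)$. So $\|F(0)\|\to0$.

\emph{The Jacobian.} We have
\[
\partial F_j/\partial u_k=\left(z_L'(\theta_j)\delta_{jk}+2\pi K(\theta_j-\theta_k)\right)/d_k,
\]
and $z_L'(\theta_j)=d_j+O(1)$. The rows have bounded $\ell^1$ norms for $u$ in a ball of fixed radius.

Suppose that $F'(0)$ is not uniformly invertible. Then along a subsequence there are vectors $u$ and indices $j$ with $\|u\|=|u_j|=1$ and $F'(0)u\to0$. We may assume that the parameters converge. If $j$ stays near an end, a pointwise limit of $u$ is a non-zero bounded solution of $Ju=0$. This is excluded on $\Omega$.

If $j$ is a bulk sequence, consider $g(x)=-2\pi\sum_kK(\theta_j^0+x-\theta_k^0)u_k/d_k$. These functions are uniformly bounded and equicontinuous on compact sets, with a bound independent of the set. Locally $u_k=g(\theta_k^0-\theta_j^0)+o(1)$. A subsequential limit is a bounded solution of $g+K*g=0$ with $|g(0)|=1$. Applying $1-G*$ gives a contradiction.

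\emph{The solution.} Cauchy's estimates bound $F''$ on a smaller ball. Newton's method gives a solution $u=o(1)$ that is holomorphic in the parameters and unique in a ball of fixed radius. Changing $k_0$, or the labels and representatives of the zeros, changes $\theta^0$ by $o(1)$ in this norm, up to permutations and periods. So the local solutions define one holomorphic function $\Lambda_L(0)$. The convergence of $\fa_L$ follows from Lemma \ref{edge}.

At $(\pi/2,0)$ the solution is the free fermion one. Nearby the Bethe vector is non-zero, so $\Lambda_L(0)$ is a root of the characteristic polynomial there, and hence everywhere. By analyticity it is the Perron root along $\varphi=0$. Since that root is simple, the same holds on any rectangle in $\cR$ joined to this segment within the domain.

Finally, (\ref{bulk}) holds for the exact roots as well. By Rouch\'e's theorem, the zeros of $1+\fa_L$ within $O(1/L)$ of the origin are simple and are all Bethe roots. Also $\mathcal Q(-i\pi)\ne0$, since roots with bounded real part are close to the real axis and all imaginary parts are bounded. So (\ref{eig}) gives $\Lambda_L(0)\ne0$.
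\end{proof}

\section{The expansion and its continuation}

\subsection{Near the free fermion point}

\begin{proposition}\label{local}
The expansion (\ref{main}) holds on a non-empty open subset of $\Omega$.
\end{proposition}

\begin{proof}
Take parameters close to $(\pi/2,0)$ with $\im\alpha\ne0$. Then $K$, $G$ and $\varphi$ are small. By (\ref{zL}), $z_L-2L\arctan e^\theta$ is uniformly small for $|\im\theta|\le\pi/4$. On the lines $\mathcal C_\pm=\mathbb R\pm i\pi/4$ define
\[
\cL[z]=\log(1+e^{\pm iz}),\qquad \langle f,\cL\rangle=-i\int_{\mathcal C_+}f\cL+i\int_{\mathcal C_-}f\cL .
\]
On $\mathcal C_\pm$ the numbers $\exp(\pm2iL\arctan e^\theta)$ lie in $\{e^{i\zeta}:\im\zeta\ge\epsilon|\zeta|\}$. So $\re(1+e^{\pm iz_L})$ is bounded below by a positive constant, and $\cL=\cL[z_L]$ is bounded.

By the argument principle $1+\fa_L$ has exactly $N$ zeros between the lines. They are the Bethe roots. For $f$ holomorphic and exponentially decaying in the strip, the residue theorem gives
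\begin{equation}\label{sum}
2\pi\sum_kf(\theta_k)=\int_{\mathbb R}fz_L'+\langle f',\cL\rangle .
\end{equation}
Take $f=K(\theta-\cdot)$, apply $1-G*$, and integrate, fixing the constant at infinity. This gives the equation of \cite{KBP,DdV},
\begin{equation}\label{nlie}
z_L(\theta)=2L\arctan e^\theta+\pi\mu+\langle G(\theta-\cdot),\cL\rangle .
\end{equation}
The choice $f=P'(x-\cdot)$ gives in the same way
\[
\sum_kP(x-\theta_k)=\frac L{2\pi}\left(P*\frac1{\cosh}\right)(x)+\varphi-\frac1{2\pi}\left\langle\frac1{\cosh(x-\cdot)},\cL\right\rangle .
\]
We have $\mathcal Q(\theta-i\pi)/\mathcal Q(\theta)=(-1)^N\exp(i\sum_kP(\theta-i\pi/2-\theta_k))$. Substitute this into (\ref{eig}) and continue $\theta$ down across $\mathcal C_+$ to zero. The residue cancels the factor $1+\fa_L$, and we obtain
\begin{equation}\label{fL}
L(f_L-f_\infty)=-\frac1{2\pi}\left\langle\frac1{\sinh},\cL\right\rangle .
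\end{equation}

Split the integrals at $\re\theta=0$. Use the variable $s$ on each half, reflecting the right half, and call the two functions $\cL^\pm(s)$. They are $O(\exp(-\epsilon e^{\re s}))$. So we may insert the indicator $\mathbf 1_L$ of $\re s\le\ell/4$, with an error smaller than any power of $L$. Up to such errors, (\ref{nlie}) says that $\cL^\pm=\cL[e^s+Y^\pm]$, where
\begin{eqnarray}
Y^\pm=\pm\pi\mu+h^\pm+\langle G(s-\cdot),\cL[e^{(\cdot)}+Y^\pm]\rangle,\label{Y}\\
h^\pm=\mathbf 1_L\left(2L\arctan\frac{e^s}{2L}-e^s-\langle G(2\ell-s-\cdot),\mathbf 1_L\cL^\mp\rangle\right).\nonumber
\end{eqnarray}

For a small bounded function $h$ on $\mathcal C_+\cup\mathcal C_-$, equation (\ref{Y}) is a contraction. Its small solution $Y(h)$ is holomorphic in $h$. So are the moments
\[
M_\sigma(h)=\langle e^{\sigma s},\cL[e^s+Y(h)]\rangle,\qquad \re\sigma>0 .
\]
Their Taylor coefficients at $h=0$ are multilinear forms. These forms are continuous in the norm $\sup|h|/(1+e^{n\re s})$ for every $n$. Indeed, differentiate (\ref{Y}) repeatedly, treating $Y-h$ as the unknown. Each factor $h$ is then multiplied by a derivative of $\cL$, which is $O(\exp(-\epsilon e^{\re s}))$.

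The poles of (\ref{G}) give $G(x)\sim\sum_\sigma g_\sigma e^{-\sigma x}$ as $\re x\to+\infty$. Here $\sigma$ runs over $1,3,5,\dots$ and $2\alpha,4\alpha,\dots$. Therefore, in the maximum norm,
\begin{equation}\label{h}
\fl h^\pm\sim\mathbf 1_L\left(\sum_{j\ge1}\frac{(-1)^je^{(2j+1)s}}{(2j+1)(2L)^{2j}}-\sum_\sigma g_\sigma(2L)^{-2\sigma}M_\sigma^\mp(h^\mp)\,e^{\sigma s}\right),
\end{equation}
and in particular $h^\pm=O(L^{-1})$. Insert (\ref{h}) into the Taylor series of the moments. By the weighted continuity, $\mathbf 1_L$ can be dropped in each multilinear term. Every moment on the right of (\ref{h}) carries a negative power of $L$. So repeated substitution gives complete expansions of all $M^\pm_\sigma(h^\pm)$ in $L^{-2}$ and $L^{-4\alpha}$. Expanding $1/\sinh$ in (\ref{fL}), we find
\begin{equation}\label{fM}
L(f_L-f_\infty)\sim\frac1\pi\sum_{\sigma=1,3,\dots}(2L)^{-\sigma}\left(M^+_\sigma(h^+)+M^-_\sigma(h^-)\right).
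\end{equation}
This is (\ref{main}).
\end{proof}

\subsection{Continuation}

\begin{lemma}\label{prop}
Let $h_L$, for large even $L$, be holomorphic and uniformly bounded on a polydisc $\mathcal B$, one of whose coordinates is $\alpha$. Suppose that $h_L\sim\sum_{k,m\ge0}h_{km}L^{-k-m\alpha}$ on a non-empty open set $\mathcal V\subset\mathcal B\cap\{\re\alpha>0\}$. Then:

(i) each $h_{km}$ extends meromorphically to $\mathcal B$, with poles only at rational $\alpha$;

(ii) if $\re(k+m\alpha)<0$ somewhere in $\mathcal B$, then $h_{km}\equiv0$;

(iii) if $\re\alpha>0$ on $\mathcal B$, then the expansion holds on $\mathcal B$.
\end{lemma}

\begin{proof}
Shrink $\mathcal V$ so that $\re\alpha\ge\epsilon$ and $|\im\alpha|\ge\epsilon$ on it. Take polydiscs with $\mathcal V\Subset\mathcal B_1\Subset\mathcal B_2\Subset\mathcal B$. By the two-constants theorem there is $\delta>0$ such that every holomorphic $g$ satisfies
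\begin{equation}\label{two}
\sup\nolimits_{\mathcal B_1}|g|\le(\sup\nolimits_{\mathcal V}|g|)^\delta(\sup\nolimits_{\mathcal B_2}|g|)^{1-\delta}.
\end{equation}
Fix $\sigma=k+m\alpha$ and $r\in\{2,3\}$, and let $(Sh)_L=h_{rL}$. Let $\Pi(x)$ be the product of the factors $x-r^{-\sigma'}$ over all other exponents $\sigma'=k'+m'\alpha$ with $k'+m'\epsilon\le A$. Put $g_L=L^\sigma(\Pi(S)h)_L$.

There is a number $n$, independent of $A$, such that $g_L=O(L^n)$ on $\mathcal B_2$ and $g_L=\Pi(r^{-\sigma})h_{km}+O(L^{n-A})$ on $\mathcal V$. By (\ref{two}), $g_{2L}-g_L=O(L^{n-\delta A})$ on $\mathcal B_1$. For large $A$ the functions $g_L$ therefore converge along powers of two to a holomorphic function $g$. The quotient $g/\Pi(r^{-\sigma})$ continues $h_{km}$. Since $\log2/\log3$ is irrational, the denominators for $r=2$ and $r=3$ vanish together only at rational $\alpha$. This proves (i). Where $\re\sigma<0$ we have $g=0$, which proves (ii).

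For (iii), subtract from $h_L$ the terms with $k+m\epsilon\le A'$, and multiply by a polynomial in $\alpha$ that clears their poles in $\mathcal B_2$. The result is $O(1)$ on $\mathcal B_2$ and $O(L^{-A'})$ on $\mathcal V$. By (\ref{two}) it is $O(L^{-\delta A'})$ on $\mathcal B_1$, and $A'$ is arbitrary.

Now fix a point with $\alpha=\alpha_0$, and let $\Sigma_L$ be the sum of the terms with $\re(k+m\alpha_0)\le A$. On a small circle around $\alpha_0$ we have $h_L-\Sigma_L=O(L^{-A_1})$ for some $A_1>A$. So the coefficients of the principal part of $\Sigma_L$ at $\alpha_0$ are $O(L^{-A_1})$. They are also finite combinations of $L^{-\sigma}(\log L)^j$ with $\re\sigma\le A$. Hence they vanish. The maximum principle extends the error bound to the inside of the circle.
\end{proof}

We can now prove (\ref{main}) on all of $\Omega$. By Proposition \ref{omega}, any point of $\Omega$ is joined to the open set of Proposition \ref{local} by a finite chain of polydiscs. By Proposition \ref{glue}, $f_L=L^{-1}\log\Lambda_L(0)$ continues along this chain. Since $\Lambda_L(0)$ is an eigenvalue of a matrix of norm $e^{O(L)}$, $\re f_L$ is bounded above. The Borel--Carath\'eodory inequality then bounds $|f_L|$ on slightly smaller polydiscs. Lemma \ref{prop} applies to each of them in turn.

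In particular $L(f_L-f_\infty)\to0$ along every chain. This fixes the branch of the logarithm, so $f_L$ and the coefficients are single-valued.

\section{Calculating coefficients}

\subsection{Reduction to three moments}

We return to the setting of Proposition \ref{local} and write $M_\sigma^\pm=M_\sigma^\pm(0)$. By Proposition \ref{glue}, $e^s+Y^+(0)$ is the function $z$ of Proposition \ref{spec}. Let $\dot\cL$ be the derivative of $\cL[z]$ in $z$. Differentiating (\ref{Y}) in $s$ and in $h$ gives
\[
z'=e^s+\langle G(s-\cdot),\dot\cL z'\rangle,\qquad \delta Y=h+\langle G(s-\cdot),\dot\cL\,\delta Y\rangle .
\]
Since $G$ is even, it follows that
\[
\delta M_1=\langle e^s,\dot\cL\,\delta Y\rangle=\langle h,\dot\cL z'\rangle=-\langle h',\cL\rangle .
\]
For $h=e^{\sigma s}$ this is $-\sigma M_\sigma$. Equations (\ref{h}) and (\ref{fM}) now give
\begin{eqnarray}
f_{10}=\frac{M_1^++M_1^-}{2\pi},\qquad f_{20}=\frac{M_3^++M_3^-+g_1M_1^+M_1^-}{4\pi},\nonumber\\
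f_{11}=\frac{2\alpha}{\pi}\,2^{-4\alpha}g_{2\alpha}M_{2\alpha}^+M_{2\alpha}^- .\label{fcoef}
\end{eqnarray}
The residues of (\ref{G}) are
\[
g_1=\frac1\pi\tan\frac{\pi\tau}2,\qquad g_3=-\frac{\sin(3\pi(\tau-2)/2)}{\pi\sin3\pi a},\qquad g_{2\alpha}=\frac\alpha\pi\tan\pi\alpha .
\]

\subsection{Evaluation of the moments}

Equation (\ref{Y}) with $h=0$ gives
\[
z(s)-e^s-\pi\mu\sim\sum_\sigma g_\sigma M^+_\sigma e^{-\sigma s},\qquad s\to+\infty .
\]
By (\ref{zq}) and (\ref{ratio}), the left side is $-i\log[D(s+i\pi-i\pi\tau)/D(s-i\pi)]$. For large $s$ this is holomorphic and locally bounded on $\Omega_1$. We apply Lemma \ref{prop} with $e^s$ in the role of $L$. It shows that the expansion holds on $\Omega_1$, with meromorphic coefficients.

Each coefficient can therefore be computed in a convenient real range of $\alpha$, with $\mu<0$. In that case $D$ is the Jost function of the perturbation $V$ of $U_0$. A term $D_\sigma\kappa^{-\sigma}$ in $\log D$ gives
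\begin{equation}\label{gM}
g_\sigma M^+_\sigma=2C^\sigma\sin(\pi\sigma(\tau-2)/2)\,D_\sigma .
\end{equation}

For $0<\alpha<1/4$, the Born series on the ray $\kappa W>0$ gives
\[
\log D=\int VI_{-\mu}(\kappa W)K_\mu(\kappa W)\,W\,dW+O(\kappa^{-4\alpha}).
\]
By (\ref{V}),
\[
D_{2\alpha}=V_1\int_0^\infty x^{2\alpha-1}I_{-\mu}K_\mu\,dx=V_1\frac{\Gamma(\alpha)\Gamma(\frac12-\alpha)\Gamma(\alpha-\mu)}{4\sqrt\pi\,\Gamma(1-\alpha-\mu)} .
\]

For large $\alpha$, $V$ vanishes to high order at zero. The total derivatives in the WKB series on the ray $W>0$ then drop out, and
\[
\log D=\frac1{2\kappa}\int_0^\infty(U-U_0)dW-\frac1{8\kappa^3}\int_0^\infty(U^2-U_0^2)dW+o(\kappa^{-3}).
\]
These integrals are the finite parts of $\int U\,dW$ and $\int U^2dW$. By (\ref{U}) they are combinations of the beta integrals
\[
\mathrm{f.p.}\int_0^\infty\frac{r^j\,\xi^{-\sigma a-1}}{(1+\xi)^{\sigma/2}}\,d\xi=\frac{\Gamma(j-\sigma a)\Gamma(\sigma\tau/2)}{\Gamma(j+\sigma/2)},\qquad\sigma=1,3 .
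\]
Using $p^2\tau^2=a\tau(1-c)/3$ and $c_0=1-3/(a\tau)$, we obtain
\[
\fl D_1=\frac{c\,\Gamma(1-a)\Gamma(a+\frac12)}{12\sqrt\pi},\qquad
D_3=-\frac{a^2\,\Gamma(-3a)\Gamma(3a+\frac32)}{72\sqrt\pi\,\tau}\left(c^2+4c+\frac{2c_0}5\right).
\]
Substitution into (\ref{gM}) gives
\begin{eqnarray*}
M_1^\pm=\frac{\pi^2c}6,\qquad M_3^\pm=-\frac{\pi^3B}{72}\left(c^2+4c+\frac{2c_0}5\right),\\
M_{2\alpha}^\pm=-(Cb)^{2\alpha}\,\frac{\pi^{3/2}\Gamma(\alpha)}{2\Gamma(\frac32+\alpha)}\,\frac{\Gamma(1+\alpha\mp\mu)}{\Gamma(\mp\mu-\alpha)} .
\end{eqnarray*}
With (\ref{fcoef}) these yield (\ref{f20}) and (\ref{f11}). Theorem \ref{t1} is proved.

Up to normalization and a constant, the XXZ energy per site is the bounded function $L^{-1}\sum_kP'(\theta_k)$. By (\ref{sum}), it obeys (\ref{fL}) with $-1/\sinh$ replaced by $(1/\cosh)'$. The term $\sigma=1$ of (\ref{fM}) is unchanged, and the term $\sigma=3$ is multiplied by $-3$. In the three coefficients this only replaces $B$ by $-B$, as stated in section 2.4.

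\subsection{Poles of the coefficients and the natural boundary}

We now prove Theorem \ref{t2}. Fix one of the lines. Its intersection with $\Omega$ is connected, because the complement in $\mathbb D$ is closed and countable.

At $\gamma=\pi/(2m+1)$ exactly two exponents in (\ref{main}) equal $4$. They belong to $f_{20}$ and $f_{1m}$. These points lie in $\cR\subset\Omega$, so the sum of the two terms is holomorphic there. But $f_{20}$ has a pole there by (\ref{f20}), unless $c=0$. That exception occurs for at most one $m$. Hence $f_{1m}\not\equiv0$ on the line for all large $m$.

Suppose that $f_L$ continued from $\mathcal V$ to $\mathcal U$ for all large $L$. Then $e^{Lf_L}$ would still be an eigenvalue. As before, $f_L$ would be uniformly bounded on a slightly smaller disc. That disc contains points with $\re\alpha<0$, at which $\re(2+4m\alpha)<0$ for large $m$. By Lemma \ref{prop}(ii), $f_{1m}$ would vanish on $\mathcal V$, and hence on the whole line. This contradiction proves the theorem.

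\section{Discussion and outlook}

We have obtained the finite size expansion of the dense loop model to all orders and found the largest domain of loop weights to which it continues.

The formulas bear on the universality question of \cite{P}. In (\ref{f20}) and (\ref{f11}) the three constants $\tan(\pi\tau/2)$, $B$ and $H$ do not depend on $\varphi$. In Lukyanov's effective Hamiltonian they correspond to the lattice couplings, while the functions of $\varphi$ that they multiply are CFT data. The ratio $f_{11}(\gamma,\varphi)/f_{11}(\gamma,0)$ is thus free of lattice constants. For percolation all three contributions fall at the same order, and the rational $L^{-4}$ coefficients of \cite{P} are their sums. We have not proved that the same ratios occur on other lattices.

Several questions remain. We do not know whether the exceptional points removed in section 4.3 are true singularities. It is open where in $\mathbb D$ the continued eigenvalue has the largest modulus. The point $Q=4$ lies on the natural boundary and is not covered. Near it the exponents $4m\alpha$ accumulate, and a uniform resummation should describe the slow drift of the effective exponents expected for $Q>4$ \cite{GRZ}.

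\end{document}
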